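# Entire equilibria of a smectic liquid crystal model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all critical points on $\mathbb R^2$ with bounded gradient of the 2D smectic energy
$$E_\varepsilon(u)=\frac12\int\frac1\varepsilon\Big(\partial_2u-\frac12(\partial_1u)^2\Big)^2+\varepsilon(\partial_{11}u)^2\,dx .$$
No condition is imposed on energy growth, monotonicity, or behavior at infinity. Apart from uniformly compressed flat layers, the critical points correspond bijectively, through an explicit formula, to bounded Jacobi matrices with a marked site. Such a critical point is stable if and only if it solves one of the two first order Bogomol'nyi–Prasad–Sommerfield equations, and it is then a minimizer. Every unstable critical point of finite Morse index comes from a finite matrix.

## 1. Introduction

This paper concerns the equilibria of the functional
$$E_\varepsilon(u)=\frac12\int_\Omega\frac1\varepsilon e_u^2+\varepsilon(\partial_{11}u)^2\,dx,\qquad e_u=\partial_2u-\frac12(\partial_1u)^2, \tag{1.1}$$
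that is, the solutions of the fourth order equation
$$\partial_2e_u-\partial_1(e_u\,\partial_1u)=\varepsilon^2\partial_1^4u. \tag{1.2}$$
Here $u$ is the displacement of the layers of a two-dimensional smectic, $e_u$ is their strain, and $\partial_{11}u$ approximates their curvature. The layers are compressed where $e_u<0$ and dilated where $e_u>0$.

The limit $\varepsilon\to0$ was analyzed by Novack and Yan. In [17] they proved compactness and a lower bound that is matched by one-dimensional walls. In [18] they obtained Besov estimates, compactness, existence of minimizers and a lower bound in the periodic setting. These results identify the cost of a wall. They leave open which structures an equilibrium can form at the scale $\varepsilon$, whether inside a wall or at a junction of walls. For equilibria with bounded gradients, a blow-up turns this into the problem of classifying the solutions of (1.2) on $\mathbb R^2$ with $\nabla u\in L^\infty$.

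The best known solutions come from the Bogomol'nyi–Prasad–Sommerfield (BPS) equations
$$e_u=\pm\varepsilon\,\partial_{11}u, \tag{1.3}$$
which were used for dislocations by Brener and Marchenko [4] and by Santangelo and Kamien [19]. The Hopf–Cole transformation linearizes (1.3), so its solutions on $\mathbb R^2$ are given by Widder's representation of positive caloric functions [24]. It is natural to ask whether all stable equilibria arise in this way, and what the others are.

For the Allen–Cahn equation, the corresponding questions are De Giorgi's conjecture [1, 7] and the structure of solutions of finite Morse index [23]. Liu and Wei [15] classified the solutions of finite index of the elliptic sine-Gordon equation. For energies of Aviles–Giga type, Jin and Kohn [11] proved that one-dimensional walls are optimal, and Ignat and Monteil [10] proved one-dimensional symmetry of minimizers on periodic strips. We are not aware of a classification on the whole plane for an energy of this type, even among minimizers.

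We give a complete classification for (1.1). By Theorem 2.8, a solution on $\mathbb R^2$ with bounded gradient is either affine with $e_u<0$, or equal up to a constant to
$$u_J(x)=2\varepsilon\log\min\Big\{\big\langle f,\exp\big(\tfrac{x_1J+x_2J^2}{\varepsilon}\big)f\big\rangle:\ f\in\ell^2(I),\ f_0=1,\ f_j=0\text{ for }j>0\Big\} \tag{1.4}$$
for a unique bounded Jacobi matrix $J$, indexed by an interval $I\subset\mathbb Z$ containing $0$. Every such matrix occurs. By Theorems 3.5 and 3.6, $u_J$ is stable exactly when $0$ is an endpoint of $I$, which is the BPS case. Otherwise its Morse index is at least $\sup_{n\in I}|n|$. We also deduce that the one-dimensional wall is the only equilibrium joining two ground states uniformly (Corollary 2.11), and that stable equilibria obey a pointwise equipartition law as $\varepsilon\to0$ (Corollary 3.7).

The algebra behind (1.4) is known. Golubović and Wang [8] related (1.1) to the KPZ equation, whose weak noise theory is governed by the imaginary time cubic Schrödinger system [12, 22]. That system has a Bäcklund transformation generating the Toda lattice [2, 20], and Toda flows are solved by factorizing an exponential of $J$ [5, 21]. These facts produce solutions. Our contribution is to show that they produce all of them, and to decide stability.

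The classification rests on three estimates. The first is an inequality in the spirit of Modica [16], which allows the Bäcklund transformation to be applied once. The second, of Li–Yau type [14], allows it to be repeated. The third bounds all the iterates uniformly. The resulting picture resembles the description of harmonic spheres in complex projective space [6]. For stability we split the translation mode into two parts and use one of them as a variation, an idea modeled on the work of Bourguignon and Lawson on Yang–Mills fields [3]. That part may be unbounded, and excluding this is the main difficulty.

Section 2 contains the estimates and the classification. Stability and the Morse index are treated in Section 3.

## 2. Classification of entire solutions

### 2.1. Preliminaries

**Definition 2.1.** A *solution* in an open set $\Omega$ is a function $u$ with $\nabla u\in L^\infty(\Omega)$ and $\partial_{11}u\in L^2_{\rm loc}(\Omega)$ that satisfies (1.2) in distributions. It is *entire* if $\Omega=\mathbb R^2$.

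A *Jacobi matrix* is a bounded symmetric operator $J$ on the real space $\ell^2(I)$, where $I\subset\mathbb Z$ is a finite or infinite interval containing $0$, such that $J_{jk}=0$ for $|j-k|>1$ and $a_n:=J_{n,n+1}>0$ whenever $n,n+1\in I$.

We remove $\varepsilon$ by writing $u(x_1,x_2)=2\varepsilon v(x_1/\varepsilon,x_2/\varepsilon)$, and we call $v$ a solution when $u$ is one. The variables of $v$ are denoted by $(x,t)$. Set
$$b=v_x,\qquad s=v_t-b^2,\qquad p=\tfrac12(s+b_x),\qquad q=\tfrac12(s-b_x),$$
so that
$$b_x=p-q,\qquad v_t=b^2+p+q. \tag{2.1}$$
We write $p[v]$, $q[v]$ when the function has to be specified. The energy equals $2\varepsilon\int s^2+v_{xx}^2$, and the BPS equations read $q=0$ and $p=0$.

Equation (1.2) becomes $s_t=2(bs)_x+b_{xxx}$, while $b_{xt}=2(bb_x)_x+s_{xx}$ holds identically. Hence (1.2) is equivalent to each one of the equations
$$p_t=2(bp)_x+p_{xx},\qquad q_t=2(bq)_x-q_{xx}. \tag{2.2}$$
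The energy and the equation are invariant under replacing $v$ by
$$v(-x,t),\qquad \check v(x,t):=-v(-x,-t),\qquad\text{or}\qquad v(x-2ct,t)-cx+c^2t. \tag{2.3}$$
The first map changes the sign of $b$, the second exchanges $p$ and $q$, and the third subtracts $c$ from $b$.

Let $\mathcal L=\partial_t-2b\,\partial_x-\partial_x^2$. For smooth $v$ and $f$,
$$(\partial_t-\partial_x^2)(fe^v)=(\mathcal Lf+2qf)e^v. \tag{2.4}$$
The equation for $p$ says $\mathcal Lp=2(p-q)p$. Therefore a smooth $v$ is a solution if and only if
$$(\partial_t-\partial_x^2)(pe^v)=2p^2e^v. \tag{2.5}$$
The equation for $q$ says $\mathcal L^*q=0$. For $f$ with sufficient decay in $x$ it gives
$$\frac d{dt}\int qf\,dx=\int q\,\mathcal Lf\,dx. \tag{2.6}$$

We will use the logarithmic cutoffs $\chi_R(z)=\zeta(\log|z|/\log R)$, $R\ge2$, where $\zeta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. They satisfy
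$$\chi_R=1\ \text{ on }B_R,\qquad\int_{\mathbb R^2}|\nabla\chi_R|^2+|\nabla^2\chi_R|^2\le\frac C{\log R}. \tag{2.7}$$

**Lemma 2.2.** *(a) If $|b|\le M$ and $f\in L^1(B_2)$ solves $f_t=2(bf)_x+f_{xx}$ in $B_2$, then $\|f\|_{L^\infty(B_1)}\le C(M)\|f\|_{L^1(B_2)}$.*

*(b) If $v$ is a solution in $B_8$ with $|\nabla v|\le M$, then $v$ is smooth in $B_1$, and $|\nabla^jv|\le C(j,M)$ there for all $j\ge1$.*

*Proof.* Let $\Gamma$ be the heat kernel and $\chi$ a cutoff function. Then
$$\chi f=\Gamma*\big((\chi_t+\chi_{xx}-2b\chi_x)f\big)+2\Gamma_x*\big((b\chi-\chi_x)f\big).$$
Since $\Gamma,\Gamma_x\in L^{4/3}_{\rm loc}(\mathbb R^2)$, four applications of Young's inequality on shrinking balls prove (a).

For (b), testing the equation with $\chi^4(v-v(0))$ gives $\int\chi^4v_{xx}^2\le C+C\int\chi^2|v_{xx}|$. So $p$ and $q$ are bounded in $L^2_{\rm loc}$. By (a), with $t$ reversed in the case of $q$, they are locally bounded.

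The formula above also shows that $f$ gains half a derivative in $x$ over $f$ and $bf$ in the Hölder scale, uniformly in $t$. By (2.1), $b$ is at least as regular in $x$ as $p$ and $q$. Iterating, we bound all $x$-derivatives of $b,p,q$. The remaining derivatives are then bounded by (2.1) and (2.2). $\square$

In particular, all derivatives of positive order of an entire solution are bounded.

### 2.2. Pointwise estimates

**Proposition 2.3.** *An entire solution $v$ is either affine with $s<0$, or satisfies $p\ge0$ and $q\ge0$ on $\mathbb R^2$.*

In the original variables, the second alternative is the inequality $e_u\ge\varepsilon|\partial_{11}u|$. The identity used in the proof is akin to the displacement convexity formulas for mean field games [9].

*Proof.* Let $\alpha=\max(-p,0)$ and $\beta=\max(-q,0)$. Their squares are of class $C^{1,1}$, and (2.2) gives, almost everywhere,
$$(\alpha^2)_t=2(b\alpha^2)_x+2b_x\alpha^2+(\alpha^2)_{xx}-2\alpha_x^2,$$
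$$(\beta^2)_t=2(b\beta^2)_x+2b_x\beta^2-(\beta^2)_{xx}+2\beta_x^2.$$
Put $g=\beta^2-\alpha^2$. The Lipschitz vector field $X=\big((\alpha^2+\beta^2)_x-2bg,\ g\big)$ on the $(x,t)$-plane satisfies
$$\operatorname{div}X=2\big(b_xg+\alpha_x^2+\beta_x^2\big).$$
The function $y\mapsto\max(-y,0)$ is nonincreasing and $1$-Lipschitz, so
$$b_xg=(p-q)(\beta-\alpha)(\alpha+\beta)\ge(\beta-\alpha)^2(\alpha+\beta).$$
Because $\alpha,\beta,b$ are bounded, it follows that $\operatorname{div}X\ge c|X|^2$ for some $c>0$. Testing with $\chi_R^2$ yields $\int\chi_R^2|X|^2\le C\int|\nabla\chi_R|^2$, and so $X=0$ by (2.7).

Thus $\alpha=\beta=m(t)$ for a continuous function $m\ge0$. At times when $m>0$ we have $p=q=-m$ and $b_x=0$, hence $m'=0$ by (2.2). Therefore $m$ is constant. If $m=0$, then $p,q\ge0$. If $m>0$, then $s=-2m$, $b_x=0$ and $b_t=(b^2+s)_x=0$, so $v$ is affine. $\square$

Let $\mathcal A$ denote the set of entire solutions with $p,q\ge0$. For $v\in\mathcal A$, each of $p$ and $q$ is either positive everywhere or identically zero. This follows from (2.2), the strong maximum principle, and uniqueness for bounded solutions of the Cauchy problem.

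**Lemma 2.4.** *Let $v\in\mathcal A$ with $p>0$, and set $\hat v=v+\log p$. Then $\hat v$ satisfies (2.2), and the associated functions are*
$$\hat b=b+p_x/p,\qquad\hat q=p,\qquad\hat p=2p-q+(\log p)_{xx}.$$
*Moreover, $\hat p\ge0$.*

*Proof.* Equation (2.5) says $(\partial_t-\partial_x^2)e^{\hat v}=2pe^{\hat v}$. Comparison with (2.4) for $f=1$ gives $\hat q=p$, and then $\hat p=\hat q+\hat b_x$ has the stated form. Furthermore,
$$2(\hat b\hat q)_x-\hat q_{xx}=2(bp)_x+p_{xx}=\hat q_t,$$
so $\hat v$ satisfies (2.2) and (2.5).

We do not yet know that $\nabla\hat v$ is bounded, so Proposition 2.3 is not available. However, $p\ge0$ implies $p_x^2\le2p\|p_{xx}\|_\infty$, and hence
$$|\hat p|\,e^{\hat v}=\big|2p^2-pq+p_{xx}-p_x^2/p\big|\,e^v\le Ce^v.$$
Fix $t_0$. For $t>t_0$ let $\sigma=1/(2(t-t_0))$ and $f=-(\hat p+\sigma)e^{\hat v}$. By (2.5) for $\hat v$ and the identity $\sigma'=-2\sigma^2$,
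$$(\partial_t-\partial_x^2)f=2\big(\sigma^2-\hat p^2-\sigma p\big)e^{\hat v}.$$
The right side is negative wherever $f>0$. So $\max(f,0)$ is a subsolution of the heat equation. It vanishes near every point of the line $t=t_0$, and it is bounded by $Ce^v\le Ce^{C(|x|+|t|)}$. The maximum principle gives $f\le0$, that is, $\hat p\ge-\sigma$. Now let $t_0\to-\infty$. $\square$

To bound $\hat b$ we use a Riccati system on each horizontal line. Given $k\in\mathbb R$ and a fixed $t$, a *$k$-splitting* of $v$ is a pair $r,\ell\in C^1(\mathbb R)$ such that
$$r+\ell=k-b,\qquad r'=r\ell-p,\qquad\ell'=q-r\ell. \tag{2.8}$$
By (2.1), either differential equation follows from the other two relations.

**Lemma 2.5.** *(a) If $p,q\ge0$, every $k$-splitting satisfies $r\ell\ge0$.*

*(b) In the setting of Lemma 2.4, let $(r,\ell)$ be a $k$-splitting of $v$ with $r,\ell\ge0$. Then $r>0$, and $\hat\ell=p/r$, $\hat r=k-\hat b-\hat\ell$ form a $k$-splitting of $\hat v$ with $\hat r,\hat\ell\ge0$.*

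*Proof.* Where $r\ell<0$, put $y=\sqrt{-r\ell}$. Then
$$(y^2)'=y^2(\ell-r)+p\ell-qr.$$
If $r<0<\ell$ at some point, then $y'\ge y^2$ from that point on, and $y$ blows up at a finite distance to the right. If $\ell<0<r$, then $y'\le-y^2$, and $y$ blows up to the left. Both are impossible, which proves (a).

In (b), a zero of $r$ would have $r'=-p<0$, contradicting $r\ge0$. So $r>0$ and $\hat\ell>0$. Next,
$$(\log\hat\ell)'=(\hat b-b)-(\ell-\hat\ell)=r-\hat r.$$
This means $\hat\ell'=\hat q-\hat r\hat\ell$, so $(\hat r,\hat\ell)$ is a $k$-splitting of $\hat v$. Since $\hat p,\hat q\ge0$, part (a) gives $\hat r\ge0$. $\square$

**Proposition 2.6.** *Let $v\in\mathcal A$, and let $M>0$ satisfy $v_t\le M^2$. Starting from $v_0=v$, define*
$$v_{n+1}=v_n+\log p[v_n]\quad(n\ge0),\qquad v_{n-1}=v_n-\log q[v_n]\quad(n\le0),$$
*stopping in either direction if the argument of the logarithm vanishes identically. This produces functions $v_n\in\mathcal A$, indexed by an interval $I\ni0$. With $b_n=\partial_xv_n$ and $p_n=p[v_n]$ for $n\in I$, and $p_n=0$ for $n\notin I$, we have*
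$$q[v_n]=p_{n-1},\qquad|b_n|\le3M,\qquad0\le p_n\le36M^2\qquad(n\in I). \tag{2.9}$$

We call $(v_n)_{n\in I}$ the *chain* of $v$.

*Proof.* By (2.1), $|b|\le M$ and $p\le M^2$. Let $k=3M$ and fix $t$. The interval $[M,4M]$ is forward invariant for the equation
$$r'=r(k-b-r)-p.$$
Solving from $x=-j$ and letting $j\to\infty$ along a subsequence, we obtain a solution on $\mathbb R$ with values in $[M,4M]$. With $\ell=k-b-r$ this is a $k$-splitting of $v$, and $\ell\ge0$ by Lemma 2.5(a). The same construction applies to $v(-x,t)$.

Suppose that $n\ge0$, that $v_n\in\mathcal A$, that $p_n>0$, and that both $v_n$ and $v_n(-x,t)$ have nonnegative $k$-splittings at every time. By Lemma 2.4, $q[v_{n+1}]=p_n$ and $p_{n+1}\ge0$. By Lemma 2.5(b), $v_{n+1}$ and its reflection again have nonnegative $k$-splittings. The first relation in (2.8) then gives $|b_{n+1}|\le k$.

The nonnegative function $p_{n+1}=p_n+\partial_xb_{n+1}$ therefore has uniformly bounded integrals over balls of radius $2$. By Lemma 2.2(a) it is bounded. So $\nabla v_{n+1}$ is bounded by (2.1), and $v_{n+1}\in\mathcal A$. This closes the induction.

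If $(r_n,\ell_n)$ are the successive splittings, then
$$p_n=r_n\ell_{n+1}\le(k-b_n)(k-b_{n+1})\le36M^2.$$
Negative indices are handled by applying the same argument to $\check v$. $\square$

### 2.3. Jacobi matrices and the classification

Let $J$ be a Jacobi matrix on $\ell^2(I)$, with standard basis $(\delta_n)$. Set
$$G=e^{xJ+tJ^2},\qquad H_n=\{f\in\ell^2(I):f_j=0\text{ for }j>n\},$$
$$D_n(x,t)=\min\{\langle f,Gf\rangle:f\in\delta_n+H_{n-1}\}\qquad(n\in I).$$
Thus (1.4) is the function corresponding to $v_J:=\log D_0$. The next lemma is a form of the factorization method of [5, 21], and we include a direct proof.

**Lemma 2.7.** *The function $v_J$ belongs to $\mathcal A$. Its chain is indexed by $I$, and*
$$b_n(0,0)=J_{nn},\qquad p_n(0,0)=a_n^2, \tag{2.10}$$
*where $a_n=0$ unless $n,n+1\in I$.*

*Proof.* The scalar product $\langle f,g\rangle_G=\langle f,Gg\rangle$ is equivalent to the standard one. Since $J$ commutes with $G$, it is symmetric for this product and has the same norm. The minimizer $f^n$ defining $D_n$ is the element of $\delta_n+H_{n-1}$ that is $G$-orthogonal to $H_{n-1}$. It depends smoothly on $(x,t)$, because the compression of $G$ to $H_{n-1}$ is invertible.

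Since $JH_j\subset H_{j+1}$ for all $j$, the vector $Jf^n$ lies in $H_{n+1}$ and is $G$-orthogonal to $H_{n-2}$. Omitting terms with indices outside $I$, we can therefore write
$$Jf^n=a_nf^{n+1}+b_nf^n+c_nf^{n-1},\qquad c_nD_{n-1}=\langle f^n,Jf^{n-1}\rangle_G=a_{n-1}D_n,$$
for some functions $b_n$. Put $p_n=a_n^2D_{n+1}/D_n$ if $n,n+1\in I$, and $p_n=0$ otherwise. Then $c_n^2D_{n-1}=p_{n-1}D_n$.

The derivatives of $f^n$ lie in $H_{n-1}$, so
$$\partial_xD_n=\langle f^n,Jf^n\rangle_G=b_nD_n,\qquad\partial_tD_n=\|Jf^n\|_G^2=(b_n^2+p_n+p_{n-1})D_n.$$
In particular, $v_n=\log D_n$ satisfies $|\partial_xv_n|\le\|J\|$ and $0\le\partial_tv_n\le\|J\|^2$.

Differentiating the orthogonality relation shows that $\partial_xf^n+Jf^n$ is $G$-orthogonal to $H_{n-1}$. Hence $\partial_xf^n=-c_nf^{n-1}$, and
$$\partial_x^2D_n=\|Jf^n\|_G^2+2\langle\partial_xf^n,Jf^n\rangle_G=\partial_tD_n-2p_{n-1}D_n. \tag{2.11}$$
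By (2.4), $q[v_n]=p_{n-1}$. By (2.1) it follows that $p[v_n]=p_n$.

If $n+1\notin I$, then $p_n=0$ and (2.5) holds trivially. Otherwise $p_ne^{v_n}=a_n^2D_{n+1}$, and (2.5) for $v_n$ is (2.11) for $D_{n+1}$. So every $v_n$ belongs to $\mathcal A$, and up to additive constants these functions form the chain of $v_J$. At the origin $G$ is the identity and $f^n=\delta_n$, which gives (2.10). $\square$

**Theorem 2.8.** *Let $\varepsilon>0$. The solutions of (1.2) on $\mathbb R^2$ with bounded gradient are exactly the following:*

1. *the affine functions with $e_u<0$;*
2. *the functions $u_J+c$, where $J$ is a Jacobi matrix, $u_J$ is given by (1.4), and $c\in\mathbb R$.*

*In the second case $I$, $J$ and $c$ are uniquely determined by $u$, and $e_u\ge\varepsilon|\partial_{11}u|$ everywhere.*

*Proof.* Affine functions are solutions. By Lemma 2.7, so is $u_J$. The same lemma shows that $I$ and $J$ can be read off from $u_J+c$, and $c$ is its value at the origin.

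By Proposition 2.3, it remains to consider $v\in\mathcal A$. Let $(v_n)_{n\in I}$ be its chain, and put $h_n=\partial_tv_n=b_n^2+p_n+p_{n-1}$. We have $p_n=e^{v_{n+1}-v_n}$ whenever $p_n\neq0$. Together with (2.1), this gives the first two Toda flows:
$$\partial_xb_n=p_n-p_{n-1},\qquad\partial_xp_n=p_n(b_{n+1}-b_n), \tag{2.12}$$
$$\partial_tb_n=p_n(b_n+b_{n+1})-p_{n-1}(b_{n-1}+b_n),\qquad\partial_tp_n=p_n(h_{n+1}-h_n). \tag{2.13}$$
A quantity $b_j$ or $h_j$ with $j\notin I$ appears only with a zero factor.

Define $J$ by (2.10). It is bounded by (2.9). The chains of $v$ and $v_J$ give two solutions of (2.12)–(2.13) that are bounded uniformly in $n,x,t$ and agree at the origin. The right sides are Lipschitz on bounded subsets of $\ell^\infty(I)^2$. Gronwall's inequality, applied first along $t=0$ and then along each vertical line, shows that the two solutions coincide. Hence $\nabla v=(b_0,h_0)=\nabla v_J$. $\square$

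**Remark 2.9.** Let $\mu$ be the spectral measure of $J$ at $\delta_0$. If $0=\min I$, then $D_0=\langle\delta_0,G\delta_0\rangle$. If $0=\max I$, then $D_0=\langle\delta_0,G^{-1}\delta_0\rangle^{-1}$. These are the cases $q\equiv0$ and $p\equiv0$, and they give respectively
$$u_J=\pm2\varepsilon\log\int e^{\pm(kx_1+k^2x_2)/\varepsilon}\,d\mu(k). \tag{2.14}$$

If $I=\{-n,\dots,m\}$ is finite, let $\sum_i\mu_i\delta_{k_i}$ be the spectral measure at the left endpoint. Heine's formula for the norms of monic orthogonal polynomials gives, up to a constant,
$$u_J=2\varepsilon\log\frac{\tau_{n+1}}{\tau_n},\qquad\tau_j=\sum_{|S|=j}\ \prod_{\substack{i,l\in S\\ i<l}}(k_i-k_l)^2\prod_{i\in S}\mu_ie^{(k_ix_1+k_i^2x_2)/\varepsilon}. \tag{2.15}$$
As $\varepsilon\to0$, this tends to the $(n+1)$-th largest of the ground states $2k_ix_1+2k_i^2x_2$. It describes a junction of finitely many walls.

**Remark 2.10.** The theorem covers all equilibria with periodic bounded gradient. For example, let $w$ be a smooth critical point of the periodic functional $\mathcal E_\varepsilon$ of [18]. Then $w=\partial_1u$ for an entire solution $u$ whose strain has mean zero in $x_1$. The inequality $e_u\ge\varepsilon|\partial_1w|$ forces $w=0$. Thus that functional has no nontrivial smooth critical points.

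The following is the analogue of Gibbons' conjecture for (1.1). It requires neither minimality nor periodicity along the wall.

**Corollary 2.11.** *Let $w^-\neq w^+$, $\bar w=\frac12(w^++w^-)$ and $\xi=x_1+\bar wx_2$. If $u$ is an entire solution and $\partial_1u\to w^\pm$ uniformly as $\xi\to\pm\infty$, then for some $\xi_0$,*
$$\partial_1u=\bar w+\frac{w^+-w^-}2\tanh\Big(\frac{|w^+-w^-|}{4\varepsilon}(\xi-\xi_0)\Big).$$

*Proof.* By (2.3) we may assume that $b\to\pm\kappa$ as $x\to\pm\infty$, uniformly in $t$, where $\kappa=|w^+-w^-|/4$. Since $v$ is not affine, $v\in\mathcal A$.

Choose $L>0$ such that $b\operatorname{sign}x\ge\kappa/2$ for $|x|\ge L$, and let $\lambda=2\|b\|_\infty+1$. Define
$$f(x)=K-\cosh\lambda x\quad(|x|\le L),\qquad f(x)=f(L)e^{-\kappa(|x|-L)/2}\quad(|x|\ge L).$$
For large $K$, the function $f$ is positive and its two corners are concave. We have $\mathcal Lf\ge\lambda$ for $|x|<L$ and $\mathcal Lf\ge\kappa^2f/4$ for $|x|>L$. By (2.6), $\frac d{dt}\int qf\ge c\int qf$ with $c>0$. As $\int qf$ is bounded and nonnegative, $q\equiv0$.

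So $u$ is given by (2.14) with the plus sign, up to a constant. Letting $x\to\pm\infty$ shows that $\pm\kappa$ are the extreme points of $\operatorname{supp}\mu$. For each fixed $x$,
$$\limsup_{t\to-\infty}|b(x,t)|\le\min\{|k|:k\in\operatorname{supp}\mu\}.$$
The uniformity of the limits therefore forces $\operatorname{supp}\mu=\{\pm\kappa\}$, which gives the stated profile. $\square$

## 3. Stability and Morse index

### 3.1. Properties of the second variation

Up to a positive factor, the second variation of the energy at a solution $v$ is
$$S(\phi)=\int(\phi_t-2b\phi_x)^2+\phi_{xx}^2-2s\phi_x^2\,dx\,dt,\qquad\phi\in C_c^\infty .$$

**Definition 3.1.** The *Morse index* of a solution is the supremum of the dimensions of subspaces of $C_c^\infty$ on which $S$ is negative definite. The solution is *stable* if its index is zero. It is a *minimizer* if no perturbation in $C_c^\infty$ lowers the energy on the support of that perturbation.

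Integration by parts gives $\int(\phi_t-2b\phi_x)\phi_{xx}=\int b_x\phi_x^2$, and hence
$$S(\phi)=\int(\mathcal L\phi)^2-4q\phi_x^2. \tag{3.1}$$
Suppose that $v\in\mathcal A$, that $\chi\in C_c^\infty$, and that $\mathcal L\phi=0$ near $\operatorname{supp}\chi$. Then $\mathcal L(\chi\phi)=\phi\mathcal L\chi-2\chi_x\phi_x$, so
$$S(\chi\phi)\le C\sup_{\operatorname{supp}\chi}(\phi^2+\phi_x^2)\int\big(|\nabla\chi|^2+|\nabla^2\chi|^2\big)-4\int_{\{\chi=1\}}q\phi_x^2. \tag{3.2}$$

Let $\mathcal H[v]$ be the space of bounded solutions of $\mathcal L\phi=0$ on $\mathbb R^2$. It contains the constants. By interior estimates, its elements have bounded derivatives.

**Lemma 3.2.** *If $v\in\mathcal A$ has $q>0$ and finite Morse index $N$, then $\dim\mathcal H[v]\le N+1$.*

*Proof.* Let $V\subset\mathcal H[v]$ be a finite-dimensional subspace containing no nonzero constant. A solution of $\mathcal L\phi=0$ with $\phi_x\equiv0$ is constant. Hence $\int_{B_r}q\phi_x^2$ is positive definite on $V$ for some $r$. By (2.7) and (3.2), the form $\phi\mapsto S(\chi_R\phi)$ is negative definite on $V$ for large $R$. So $\dim V\le N$. $\square$

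By (2.2) there is a function $\Theta$ such that
$$\Theta_x=p,\qquad\Theta_t=2bp+p_x,\qquad\Theta(0,0)=0.$$
It satisfies $\mathcal L\Theta=0$. In view of $b_x=p-q$, it is the part of the translation mode $b$ that belongs to $p$.

**Lemma 3.3.** *Let $v\in\mathcal A$ have chain $(v_n)_{n\in I}$. If $\Theta$ is bounded, then $\dim\mathcal H[v]\ge1+\sup I$.*

*Proof.* Since $\Theta$ is bounded and $p_n-p_{n-1}=\partial_xb_n$, we have $\sup_t\int p_n\,dx<\infty$ for each $n$. Let $n,n+1\in I$ and $g\in\mathcal H[v_{n+1}]$. Using (2.2) and $b_{n+1}=b_n+\partial_xp_n/p_n$, we find
$$(p_ng)_t=\big(2b_np_ng+(p_ng)_x\big)_x.$$
The flux on the right is bounded by $Cp_n$, by (2.12). It tends to zero as $x\to-\infty$, because $p_n(\cdot,t)$ is integrable and uniformly continuous. Hence
$$\phi(x,t)=\int_{-\infty}^x(p_ng)(y,t)\,dy$$
belongs to $\mathcal H[v_n]$. The map $g\mapsto\phi$ is injective, and its range contains no nonzero constant. So $\dim\mathcal H[v_n]\ge1+\dim\mathcal H[v_{n+1}]$, and the claim follows by iteration. $\square$

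### 3.2. The index bound and the classification of stable solutions

A priori $\Theta$ may grow linearly, as it does for a periodic array of walls. We now show that finite index excludes any growth.

**Proposition 3.4.** *If $v\in\mathcal A$ has $p,q>0$ and finite Morse index, then $\Theta$ is bounded.*

*Proof.* Constants may depend on $v$, but not on the parameters $R,K\ge1$ below. Write
$$Q_R=(-R,R)^2,\qquad O(R)=\int_{Q_R}qp^2 .$$

*Step 1: an estimate for bounded solutions.* There is $R_0\ge1$ such that $S\ge0$ on functions supported outside $Q_{R_0}$. Otherwise there would be infinitely many negative directions with disjoint supports.

Let $\phi$ be complex valued, with $\mathcal L\phi=0$, $|\phi|\le K$ and $|\phi_x|\le p$ in $Q_{2R}$. We claim that
$$\int_{Q_R}q|\phi_x|^2\le CK^2. \tag{3.3}$$
The part of the integral in $Q_{2R_0}$ is at most $O(2R_0)$. If $R>2R_0$, choose $\chi$ supported in $Q_{2R}\setminus\overline{Q_{R_0}}$, equal to $1$ on $Q_R\setminus Q_{2R_0}$, and with $\int|\nabla\chi|^2+|\nabla^2\chi|^2\le C$. Applying (3.2) to the real and imaginary parts of $\phi$ proves (3.3).

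*Step 2: bounded solutions that imitate $\Theta$.* Let $F=Ke^{i\Theta/K}$. Then
$$|F_x|=p,\qquad|\mathcal LF|=p^2/K.$$
Let $\phi$ be the bounded solution of $\mathcal L\phi=0$ for $t>-2R$ that equals $F$ at $t=-2R$. The maximum principle gives $|\phi|\le K$. For each $\vartheta$, the function $\operatorname{Re}(e^{i\vartheta}\phi_x)$ solves the same linear equation as $p$, so comparison gives $|\phi_x|\le p$. Thus $\psi=F-\phi$ satisfies
$$|\psi|\le2K,\qquad|\psi_x|\le2p. \tag{3.4}$$

With the weight $\omega(x)=\exp\big(-\sqrt{1+x^2/R^2}\big)$, set
$$Y=\sup_{|t|\le2R}\int q\omega|\psi|^2dx+\iint_{|t|<2R}q\omega|\psi_x|^2,\qquad W(R)=\iint_{|t|<2R}qp^2\omega^{2/3}.$$
Both are finite. We claim that
$$\operatorname*{osc}_{Q_{2R}}\Theta>K\quad\Longrightarrow\quad Y\le C\frac{W(R)}K+C\Big(\frac{W(R)}K\Big)^{3/2}. \tag{3.5}$$

Since $|\omega'|+|\omega''|\le C\omega/R$, Young's inequality gives
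$$\mathcal L(\omega|\psi|^2)\le\frac2K\omega p^2|\psi|-\omega|\psi_x|^2+\frac CR\omega|\psi|^2.$$
We insert this in (2.6) and use Gronwall's inequality, recalling that $\psi=0$ at $t=-2R$. The result is
$$Y\le\frac CK\iint_{|t|<2R}qp^2\omega|\psi|. \tag{3.6}$$

Next we bound $\psi$ pointwise in terms of $Y$. By (2.9) and (2.12),
$$|\Theta_t|=p\,|b_0+b_1|\le6M\,\Theta_x.$$
Let $\Lambda=2+24M$. It follows that, for each $|t|\le2R$, all values of $\Theta$ on $Q_{2R}$ lie between $\Theta(-\Lambda R,t)$ and $\Theta(\Lambda R,t)$. Under the hypothesis of (3.5), we therefore have
$$\int_{-\Lambda R}^{\Lambda R}p(y,t)\,dy\ge K\qquad(|t|\le2R).$$

Fix $(x,t)$ with $|t|\le2R$, and let $d=|\psi(x,t)|$ and $\rho=\max(|x|,\Lambda R)$. Since $d/4\le K/2$, there is an interval $U\subset[-\rho,\rho]$ with endpoint $x$ such that $\int_Up\,dy=d/4$. On $U$ we have $|\psi|\ge d/2$ by (3.4), and $\omega\ge c\,\omega(x)$. The relation $q=p-b_x$ gives
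$$\int_Uq\,dy\ge d/4-2\|b\|_\infty.$$
So either $d\le16\|b\|_\infty$, or $\omega(x)d^3\le CY$. In both cases
$$\omega|\psi|\le C\omega^{2/3}\big(1+Y^{1/3}\big).$$
Now (3.6) becomes $Y\le C(W(R)/K)(1+Y^{1/3})$, which implies (3.5).

*Step 3: $qp^2$ is integrable.* Take $K=(1+W(R))^{3/7}$. If $\operatorname{osc}_{Q_{2R}}\Theta\le K$, then (3.3) applies to $\Theta$ itself and gives $O(R)\le CK^2$. Otherwise $p=|F_x|\le|\phi_x|+|\psi_x|$ gives $O(R)\le CK^2+CY$, and (3.5) applies. In both cases
$$O(R)\le C\big(1+W(R)\big)^{6/7}. \tag{3.7}$$

Suppose that $O(R)\le AR^\theta$ for all $R\ge1$, where $A\ge1$ and $0\le\theta\le2$. Since
$$W(R)\le C\sum_{j\ge2}e^{-2j/3}\,O(jR),$$
inequality (3.7) yields $O(R)\le C_*A^{6/7}R^{6\theta/7}$, with $C_*\ge1$ independent of $A$ and $\theta$. We may start with $\theta=2$, because $qp^2$ is bounded. Under iteration the exponent tends to zero, while the constant remains at most $\max(A,C_*^7)$. Therefore
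$$\int_{\mathbb R^2}qp^2<\infty. \tag{3.8}$$

*Step 4: conclusion.* Suppose that $\Theta$ is unbounded, and fix $K$. The hypothesis of (3.5) holds for all large $R$, and then (3.8) gives $Y\le C/K$. Let $R\to\infty$. By interior estimates, a subsequence of the functions $\operatorname{Im}\phi$ converges locally smoothly to some $\phi_K\in\mathcal H[v]$ with
$$\int_{\mathbb R^2}q\,\big|p\cos(\Theta/K)-\partial_x\phi_K\big|^2\le\frac CK.$$
By (3.8) and dominated convergence, $\partial_x\phi_K\to p$ in $L^2(q\,dx\,dt)$ as $K\to\infty$.

The space $\mathcal H[v]$ is finite dimensional by Lemma 3.2. Hence $p=\phi_x$ for some $\phi\in\mathcal H[v]$. Then $\Theta-\phi$ is independent of $x$ and is annihilated by $\mathcal L$, so it is constant. This contradicts the unboundedness of $\Theta$. $\square$

**Theorem 3.5.** *Let $J$ be a Jacobi matrix on $\ell^2(I)$, and suppose that $0$ is not an endpoint of $I$. Then the Morse index of $u_J$ is at least $\sup_{n\in I}|n|$. In particular, if the index is finite, then $J$ is a finite matrix and $u_J$ has the form (2.15).*

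*Proof.* Since $\pm1\in I$, we have $p,q>0$. Assume that the index $N$ is finite. Proposition 3.4 and Lemmas 3.3 and 3.2 give
$$1+\sup I\le\dim\mathcal H[v_J]\le N+1.$$
The solution $\check v_J$ has the same index, and its chain is indexed by $-I$. So $-\inf I\le N$ as well. $\square$

**Theorem 3.6.** *For a solution $u$ of (1.2) on $\mathbb R^2$ with bounded gradient, the following are equivalent.*

1. *$u$ is stable.*
2. *$u$ is a minimizer.*
3. *Either $u$ is affine with $e_u<0$, or $u$ solves one of the BPS equations (1.3). In the latter case it is given, up to a constant, by (2.14) with a compactly supported probability measure $\mu$.*

*Proof.* Clearly (2) implies (1). Theorems 2.8 and 3.5, together with Remark 2.9, show that (1) implies (3).

For BPS solutions, (2) follows from the decomposition used in [17, 19]:
$$s^2+v_{xx}^2=4q^2+2sv_{xx}=4p^2-2sv_{xx},\qquad sv_{xx}=\partial_x\big(v_tv_x-\tfrac13v_x^3\big)-\partial_t\big(\tfrac12v_x^2\big).$$
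The integral of the divergence is unchanged by compactly supported perturbations.

Finally, let $v$ be affine with $s=-m<0$. The strain $\tilde s$ of $v+\phi$ satisfies
$$\tilde s^2\ge m^2-2m(\phi_t-2b\phi_x)+2m\phi_x^2,$$
and the middle term integrates to zero. So $v$ is a minimizer. $\square$

Returning to the limit $\varepsilon\to0$, we find that stable equilibria satisfy (1.3) asymptotically wherever they are not compressed. This includes the cores of walls and their junctions.

**Corollary 3.7.** *Let $\varepsilon_j\to0$, and let $u_j$ be stable solutions of (1.2) in $\Omega$ with $\varepsilon=\varepsilon_j$ and $\sup_j\|\nabla u_j\|_{L^\infty}<\infty$. Then*
$$\max(e_{u_j},0)-\varepsilon_j|\partial_{11}u_j|\longrightarrow0\qquad\text{locally uniformly in }\Omega.$$

*Proof.* Let $z_j$ be any sequence in a compact subset of $\Omega$. By Lemma 2.2(b), a subsequence of the functions
$$v^j(z)=\frac{u_j(z_j+\varepsilon_jz)-u_j(z_j)}{2\varepsilon_j}$$
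converges locally smoothly to an entire solution $v$. Stability passes to the limit. By Theorem 3.6 and Proposition 2.3, $\max(s,0)=|v_{xx}|$ everywhere. Evaluating at the origin shows that the quantity in the statement tends to zero at $z_j$ along this subsequence. Since the argument applies to every subsequence, the claim follows. $\square$

**Remark 3.8.** Theorem 3.5 gives only a lower bound. For $I=\{-n,\dots,m\}$ we expect the index to equal $nm$, but we have not proved any upper bound when $n,m\ge1$. The method is also specific to two dimensions. For the 3D smectic energy, the equations corresponding to (2.2) contain the Gaussian curvature of the layers as a source term, and the three-dimensional questions raised in [18] are not settled here.
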